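\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathcal H^1}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Q}{\mathcal Q}
\DeclareMathOperator{\dist}{dist}

\title[Sharp-interface limit for multi-well materials]{Integral representation of the sharp-interface limit for planar multi-well grade two materials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $\Gamma$-limit of the singularly perturbed energies of solid-solid phase transitions is identified in the plane, for any finite number of frame-indifferent wells and on any bounded Lipschitz domain. No compatibility, separation or symmetry condition is placed on the wells, so junctions and stress-free inclusions may occur.

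The limit is a surface integral over the jump set of the gradient of a map of bounded hessian. Its density is given by a cell formula with Dirichlet boundary conditions. The same result is obtained for any finite set of point wells.

\medskip
\noindent 2020 AMS subject classifications: 49J45, 49Q20, 74N15, 74B20
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The stored energy of a non-simple grade two material depends on the first two gradients of the deformation \cite{T}. In martensitic crystals the elastic energy vanishes on several wells, one for each phase or variant \cite{BJ}, and the second gradient accounts for the cost of the interfaces between them.

Sharp-interface descriptions of such materials are set in the space $BH$ of maps of bounded hessian, see for instance \cite{BL}. In this space Barroso and Zappale \cite{BZ} obtained an integral representation for a relaxed optimal design energy. They characterise its surface density by a sequential formula, and show that a cell formula with prescribed boundary values is a lower bound. The comparison between these two kinds of formula is also the main difficulty in a more basic problem, which is to derive the interfacial energy from grade two elasticity. This means computing the $\Gamma$-limit, as $\e\to0^+$, of
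\begin{equation}\label{model}
\int_\Omega \Big[\frac1\e W(\nabla u)+\e|\nabla^2u|^2\Big]\,dx .
\end{equation}

For two point wells, and under structural or symmetry hypotheses on $W$, the limit was found by Conti, Fonseca and Leoni \cite{CFL}, see also \cite{De}. Conti and Schweizer \cite{CS1} treated two frame-indifferent wells on strictly star-shaped planar domains, and in \cite{CS2} the geometrically linear model. Davoli and Friedrich \cite{DF1,DF2} considered two wells in any dimension, with an additional anisotropic penalisation. Space-dependent wells are studied in \cite{DDFS}.

With two wells, every limit of finite energy is locally a simple laminate \cite{DM}. A recovery sequence can then be assembled from profiles that cross the whole body. Most martensitic transformations, however, have three or more variants. In that case interfaces can meet at junctions, and there can be stress-free inclusions of one group of phases in another, see \cite{CKZ} and \cite[Remark 1]{JL}. Countably many such inclusions can be arranged so that the closure of the interface has positive area. Compactness is known for discrete multi-well models \cite{KLLR}, and rigidity estimates hold under conditions on the wells that exclude stress-free inclusions \cite{CC,JL}. To the best of our knowledge, the $\Gamma$-limit of \eqref{model} has not been identified for more than two frame-indifferent wells.

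In this paper we identify it in the plane, for every finite family of wells. We consider two settings at once:
\begin{itemize}
\item[(F)] \emph{frame-indifferent wells}: $d=2$, $\G=SO(2)$ and $\det A_i>0$;
\item[(P)] \emph{point wells}: $d\ge1$ and $\G=\{I\}$.
\end{itemize}
Here $A_1,\dots,A_m\in\R^{d\times2}$, the wells $K_i:=\G A_i$ are distinct, and $K:=\bigcup_iK_i$. Let $f:\R^{d\times2}\times\R^{d\times2\times2}_s\to[0,+\infty)$ be continuous, with $f(RF,R\xi)=f(F,\xi)$ for $R\in\G$, and assume that, for some $c_0\ge1$,
\begin{equation}\label{growth}
c_0^{-1}\big(\dist^2(F,K)+|\xi|^2\big)\le f(F,\xi)\le c_0\big(\dist^2(F,K)+|\xi|^2\big).
\end{equation}
We study the energy
$$
E_\e(u;U):=\frac1\e\int_U f(\nabla u,\e\nabla^2u)\,dx ,
$$
extended as $+\infty$ outside $H^2$. The choice $f(F,\xi)=W(F)+|\xi|^2$ gives \eqref{model}.

An \emph{interface type} is a triple $\tau=(i,j,\nu)$, with $i\ne j$ and $\nu\in\mathbb S^1$, such that $A_i+P\otimes\nu\in K_j$ for some $P\in\R^d$. We identify $(i,j,\nu)$ with $(j,i,-\nu)$. The vector $P$ is unique, and we set
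$$
u_\tau(x):=A_ix+P\,(x\cdot\nu)_+ .
$$
There are finitely many types. Indeed, in case (F), $\nu^\perp$ is a null vector of the non-zero quadratic form $A_i^TA_i-A_j^TA_j$. The limit deformations belong to
$$
\A(\Omega):=\{u\in BH(\Omega;\R^d):\nabla u\in K\text{ a.e.}\}.
$$
For such a map, $\Hh$-a.e.\ point $x$ of the jump set $S_{\nabla u}$ has a type $\tau_u(x)$, see Subsection \ref{sBH}.

Let $Q_\nu$ be the open unit square centred at $0$ with two sides orthogonal to $\nu$, and let $u^t$ denote the mollification of $u$ at scale $t$. The sequential density and the Dirichlet density are
\begin{align*}
k(\tau)&:=\inf\Big\{\liminf_{n}E_{\e_n}(u_n;Q_\nu):\ \e_n\to0^+,\ u_n\to u_\tau\text{ in }L^1(Q_\nu;\R^d)\Big\},\\
\kappa(\tau)&:=\inf\Big\{E_\e(u_\tau^\e+\varphi;Q_\nu):\ 0<\e<\tfrac12,\ \varphi\in C_c^\infty(Q_\nu;\R^d)\Big\}.
\end{align*}

\begin{Theorem}\label{main}
Assume {\rm(F)} or {\rm(P)}, let $f$ be as above, and let $\Omega\subset\R^2$ be a bounded, connected, open set with Lipschitz boundary.
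\begin{itemize}
\item[i)] If $\e_n\to0^+$ and $\sup_nE_{\e_n}(u_n;\Omega)<+\infty$ then, up to a subsequence and to additive constants, $u_n$ converges in $H^1(\Omega;\R^d)$ to a map in $\A(\Omega)$.
\item[ii)] For every interface type, $k(\tau)=\kappa(\tau)\in(0,+\infty)$.
\item[iii)] As $\e\to0^+$, the functionals $E_\e(\cdot;\Omega)$ $\Gamma$-converge in $L^1(\Omega;\R^d)$ to
$$
E_0(u):=\begin{cases}\displaystyle\int_{S_{\nabla u}}\kappa(\tau_u(x))\,d\Hh(x),&\text{if }u\in\A(\Omega),\\[2mm]
+\infty,&\text{otherwise.}\end{cases}
$$
\end{itemize}
\end{Theorem}

Thus the limit is local, and junctions carry no energy. Even for two wells the theorem gives new information: it removes the star-shapedness required in \cite{CS1} and, in the plane and for quadratic growth, the structural hypotheses of \cite{CFL}. We make no claim in dimension three, or for densities that blow up as $\det F\to0^+$.

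The heart of the theorem is ii). The usual cut-off argument does not prove it, because ending a transition layer of thickness $r$ costs about $r^2/\e$, and nothing relates $r$ to $\e$ along an optimal sequence. With several wells the layer may really be thick, since an interface may split into other interfaces on many intermediate scales.

We argue with one extremal type, which minimises first the ratio $k/\kappa$ and then $k$. Where its layer has thickness $r$, we replace $\e$ by a parameter comparable to $r$. At that parameter the layer can be ended cheaply, and this gives an inequality for the Dirichlet energies of the interfaces seen inside it. Extremality then forces the layer to consist mostly of a single flat interface, so that it is in fact thinner than $r$. This descent continues, without accumulation of errors, until $r$ is comparable to $\e$.

Several tools come from earlier work. Lemma \ref{calm} follows the arguments on segments and degree in \cite{CS1,JL}. Lemma \ref{line} is a version, for arbitrary wells, of the $H^{1/2}$-rigidity on lines of \cite{CS1}; a related graded construction appears in \cite{CFI}. The lower bound uses the blow-up method \cite{FM}. Upper bounds by mollification and local correction go back to \cite{CDL,P}.

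The paper is arranged as follows. Section \ref{prelim} contains the notation and the basic estimates. In Section \ref{aux} we prove a coarse-graining result and two rigidity lemmas. Theorem \ref{main} is proved in Section \ref{proof}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
We use the following conventions.
\begin{itemize}
\item $B(x,\rho)$ is an open disc, $B_\rho:=B(0,\rho)$, and $\lambda B$ is the disc concentric with $B$ whose radius is $\lambda$ times that of $B$.
\item $|U|$ is the area of $U$, and $U_\rho:=\{x\in U:\dist(x,\partial U)>\rho\}$.
\item $u^t:=u*\varrho_t$, where $\varrho\in C_c^\infty(B_1)$ is a fixed radial mollifier. Affine maps are left unchanged.
\item $\chi_1,\dots,\chi_m:\R^{d\times2}\to[0,1]$ are fixed $\G$-invariant Lipschitz functions with disjoint supports. Each $\chi_i$ equals $1$ near $K_i$, and $\dist(\cdot,K)=\dist(\cdot,K_i)$ on its support.
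\item $C$ and $c$ are positive constants which depend only on $f$ and on these fixed objects. Any further dependence is indicated.
\end{itemize}

\subsection{Rigidity and $BH$ fields}\label{sBH}

We recall that $u\in BH$ if $u\in W^{1,1}$ and $\nabla u\in BV$, and we refer to \cite{AFP} for $BV$ functions and Caccioppoli partitions. Let $U\subset\R^2$ be a bounded, connected Lipschitz domain. We use the following two results.

\begin{Theorem}[\cite{FJM}]\label{FJM}
For every $u\in H^1(U;\R^2)$ there exists $R\in SO(2)$ such that
$$\int_U|\nabla u-R|^2\,dx\le C(U)\int_U\dist^2(\nabla u,SO(2))\,dx.$$
The constant is invariant under dilations, and uniform under uniformly bi-Lipschitz changes of $U$.
\end{Theorem}

\begin{Theorem}[\cite{CGP}]\label{CGP}
If $v\in SBV(U;\R^2)$, $\Hh(J_v)<+\infty$ and $\nabla v\in SO(2)$ a.e., then $v$ is a rigid motion on each set of a Caccioppoli partition of $U$.
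\end{Theorem}

By a linear change of variables, both results extend to each well $K_i$ in case (F). In case (P) the analogue of Theorem \ref{FJM} is trivial.

Suppose that $u$ is Lipschitz, that $\nabla u\in K$ a.e., and that the sets $\{\nabla u\in K_i\}$ have finite perimeter. This holds if $u\in\A(U)$, since then $\chi_i(\nabla u)\in BV$. In case (F), apply Theorem \ref{CGP} to the map equal to $u$ on $\{\nabla u\in K_i\}$ and to $A_ix$ elsewhere. We find, in both cases, that $\nabla u$ is constant on each set of a Caccioppoli partition, so $u\in\A(U)$.

At $\Hh$-a.e.\ $x\in S_{\nabla u}$, the maps $(u(x+s\,\cdot)-u(x))/s$ converge in $H^1_{\rm loc}$, as $s\to0^+$, to a continuous map with two gradients. A single well has no rank-one connections. Hence this limit is $Ru_\tau$ for some $R\in\G$ and some type $\tau=:\tau_u(x)$, and
\begin{equation}\label{jump}
\Hh(S_{\nabla u})\le\sum_i|D(\chi_i(\nabla u))|(U).
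\end{equation}

\subsection{Basic estimates}

By \eqref{growth}, $E_\e$ is continuous on $H^2$. Since $\chi_i$ is locally constant near $K$, Young's inequality gives
\begin{equation}\label{MM}
\int_U|\nabla(\chi_i(\nabla u))|\,dx\le C\int_U\dist(\nabla u,K)\,|\nabla^2u|\,dx\le CE_\e(u;U).
\end{equation}

\begin{Lemma}\label{local}
Let $B$ be a disc or a square of diameter $\rho$, let $u\in H^2(B;\R^d)$ and set $e:=E_\e(u;B)$. There exists $F\in K$ such that
$$\int_B|\nabla u-F|^2\,dx\le C\big(\e e+\min\{e^2,\rho^2\}\big)\le C(\e+\rho)e.$$
\end{Lemma}
\begin{proof}
Let $S_j:=\{\chi_j(\nabla u)=1\}$, and let $S_i$ have the largest area. We have $|B\setminus\bigcup_jS_j|\le C\e e$. For $j\neq i$, the function $\chi_j(\nabla u)$ equals $1$ on $S_j$ and $0$ on $S_i$. The Sobolev--Poincar\'e inequality and \eqref{MM} therefore give $|S_j|\le Ce^2$, and clearly $|S_j|\le\rho^2$. Since $\dist(\nabla u,K_i)\le\dist(\nabla u,K)+C\mathbf 1_{B\setminus S_i}$, the claim follows from Theorem \ref{FJM}.
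\end{proof}

For every $F\in K$, \eqref{growth} implies
\begin{equation}\label{point}
f\big(\nabla u^t(x),t\nabla^2u^t(x)\big)\le\frac C{t^2}\int_{B(x,t)}|\nabla u-F|^2\,dy .
\end{equation}
We bound the right-hand side by Lemma \ref{local}, or by the Poincar\'e inequality in $BV$, and integrate in $x$. This yields
\begin{align}
E_t(u^t;U)&\le CE_\e(u;U+B_t)&&\text{if }t\ge\e,\label{moll}\\
E_t(u^t;U)&\le C\Hh\big(S_{\nabla u}\cap(U+B_t)\big)&&\text{if }u\in\A .\label{moll0}
\end{align}

\begin{Proposition}\label{compact}
Statement {\rm i)} of Theorem \ref{main} holds, and the limit satisfies $\Hh(S_{\nabla u})\le C\liminf_nE_{\e_n}(u_n;\Omega)$ along the subsequence.
\end{Proposition}
\begin{proof}
By Lemma \ref{local}, $\int_{\Omega_{2t}}|\nabla u_n-\nabla u_n^t|^2\,dx\le Ct\,E_{\e_n}(u_n;\Omega)$ for $t\ge\e_n$. Hence $\{\nabla u_n\}$ is relatively compact in $L^2_{\rm loc}$. It is relatively compact in $L^2$ because $\dist(\nabla u_n,K)\to0$ in $L^2$. The remaining claims follow from \eqref{MM}, from Subsection \ref{sBH} and from \eqref{jump}.
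\end{proof}

\begin{Lemma}\label{cell}
Let $\tau=(i,j,\nu)$ be a type.
\begin{itemize}
\item[i)] $0<k(\tau)\le\kappa(\tau)<+\infty$.
\item[ii)] If $S$ is an open strip of width $\ell$ parallel to $\nu$, $t>0$, and $\varphi\in H^2$ has compact support in $S$, then $E_t(u_\tau^t+\varphi;S)\ge\kappa(\tau)\ell$.
\item[iii)] $\kappa(\tau)=\lim_{\e\to0^+}\inf\{E_\e(u^\e_\tau+\varphi;Q_\nu):\varphi\in C^\infty_c(Q_\nu;\R^d)\}$.
\end{itemize}
\end{Lemma}
\begin{proof}
In ii) we may take $\varphi$ smooth. Place $n$ copies of $\varphi$ side by side along the interface and rescale by $1/(n\ell)$. For large $n$ this gives a competitor for $\kappa(\tau)$ with energy $E_t(u^t_\tau+\varphi;S)/\ell$, which proves ii). These competitors converge to $u_\tau$, so $k\le\kappa$. Positivity follows from Proposition \ref{compact}.

For iii), take a competitor with parameter $\e_0$ and place $\lfloor\e_0/\e\rfloor$ copies of it, rescaled by $\e/\e_0$, along the interface. The uncovered part of the interface costs at most $C\e/\e_0$.
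\end{proof}

\section{Auxiliary results}\label{aux}

\subsection{Flat squares and coarse graining}\label{sflat}

Fix $\gamma\in(0,1/10)$. By Lemma \ref{cell} there exist $\vartheta\in(0,\gamma)$ and $\varphi_\tau\in C_c^\infty(Q_\nu;\R^d)$ such that $E_\vartheta(u_\tau^\vartheta+\varphi_\tau;Q_\nu)<\kappa(\tau)+\gamma$ for every type $\tau$.

A square $Q=x+sQ_\nu$ is called \emph{flat} for $u$, of type $\tau_Q=\tau=(i,j,\nu)$, if $u$ is defined on $x+2sQ_\nu$ and
$$
\big\|s^{-1}\big(u(x+s\,\cdot)-c\big)-Ru_\tau\big\|_{H^1(2Q_\nu)}<\eta\quad\text{for some }R\in\G,\ c\in\R^d .
$$
We then set $\varphi_Q:=sR\varphi_\tau((\cdot-x)/s)$ and $\Psi_\tau:=\chi_j-\chi_i$. We choose $\eta=\eta(\gamma)>0$ so small that every flat square has the following properties, where $t=\vartheta s$.
\begin{itemize}
\item[(Q1)] $E_t(u^t+\varphi_Q;Q)\le(\kappa(\tau)+\gamma)s$.
\item[(Q2)] $E_\e(u;Q)\ge(k(\tau)-\gamma)s$ if $\e\le\eta s$.
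\item[(Q3)] $\big|\int_Q\nabla(\chi_l(\nabla u^t))\,dx-(\delta_{lj}-\delta_{li})s\nu\big|\le\gamma s$ for $l=1,\dots,m$.
\item[(Q4)] The mean of $\Psi_\tau(\nabla u)$ over $x+s\{|y\cdot\nu^\perp|<\frac12,\ \frac12<\pm y\cdot\nu<1\}$ differs from $\pm1$ by less than $\frac14$.
\end{itemize}
Property (Q2) holds by the definition of $k$. The other three hold for $u_\tau$ with strict inequality, and they involve quantities that are continuous in $H^1(2Q_\nu)$.

An \emph{$s$-family} for $u$ is a finite family $\Q$ of disjoint flat squares of side $s$, in which the squares with normal $\pm e_2$ project onto intervals of one grid of mesh $s$ on the $x_1$-axis.

\begin{Lemma}\label{cover}
Let $U$ be a bounded Lipschitz domain, $u\in\A(U)$ and $\omega>0$. For every small $s$ there is an $s$-family $\Q$, with grid $s\mathbb Z$ and contained in a compact subset of $U$ independent of $s$, such that
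\begin{gather*}
\sum_{Q\in\Q}\kappa(\tau_Q)s\le\int_{S_{\nabla u}}\kappa(\tau_u)\,d\Hh+\omega,\\
\Hh\big(\{y\in S_{\nabla u}:B(y,\vartheta s)\text{ lies in no }Q\in\Q\}\big)\le\omega+C\gamma\Hh(S_{\nabla u}).
\end{gather*}
\end{Lemma}
\begin{proof}
By rectifiability and Egorov's theorem, there are finitely many disjoint compact sets $\Sigma\subset S_{\nabla u}$ which exhaust $S_{\nabla u}$ up to length $\omega/2$ and have the following properties. On each $\Sigma$ the type is constant, say with normal $\nu$, and the blow-ups converge uniformly. Moreover, $\Sigma$ lies on the graph of a $\frac18$-Lipschitz function over the line $\R\nu^\perp$.

Divide this line into the intervals of the grid of mesh $s$ through $0$. For each interval whose closure meets the projection of $\Sigma$, pick a point of $\Sigma$ above it. Take the square over that interval whose middle line passes through this point. For small $s$ all these squares are flat and disjoint. The sum of the sides of those associated with $\Sigma$ tends to the length of the projection of $\Sigma$, which is at most $\Hh(\Sigma)$. This proves the first inequality.

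Within each square, $\Sigma$ stays at distance at most $s/8$ from the middle line. Only a part of length $C\vartheta s$ is within $\vartheta s$ of the boundary of the square, and the second inequality follows.
\end{proof}

The next result is the analogue of Lemma \ref{cover} for maps with $\e>0$. It is essential that $M$ does not depend on the map or on the size of the rectangle.

\begin{Proposition}\label{coarse}
There exists $M=M(\gamma)\ge1/\eta$ with the following property. Let $D$ be a rectangle with sides parallel to the axes, $u\in H^2(D;\R^d)$ and $r\ge M^2\e$. Then there are $s\le r/100$, with $t:=\vartheta s\ge r/M$, and an $s$-family $\Q$ for $u$ in $D$ such that
$$
E_t\Big(u^t;D_{2r}\setminus\bigcup\Q\Big)\le C\gamma E_\e(u;D).
$$
In particular $\e\le\min\{t,\eta s\}$, so that {\rm(Q2)} applies.
\end{Proposition}
\begin{proof}
By scaling, let $r=1$. Suppose that the statement fails for $M=n$, with data $D^n,u_n$ and $\e_n\le n^{-2}$. We find a number $s=2^{-l}$, $l\ge7$, for which the estimate holds along a subsequence. This is a contradiction.

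After a translation, the points within $2\gamma$ of the lines of the integer grid carry at most $8\gamma E_{\e_n}(u_n;D^n)$. By \eqref{moll}, it remains to consider the inner parts $Z_\gamma$ of the grid squares $Z\subset D^n$. Set $e_Z:=E_{\e_n}(u_n;Z)$, and give $Z$ the weight $e_Z/\sum_{Z'}e_{Z'}$. If the sum vanishes there is nothing to prove. By \eqref{moll} we always have $E_t(u_n^t;Z_\gamma)\le Ce_Z$, so squares of total weight $C\gamma$ may be ignored.

Along a subsequence, the weighted distributions of the numbers $e_Z$ converge to a probability measure $\pi$ on $[0,+\infty]$. Choose $\alpha\in(0,1)$ such that
\begin{equation}\label{pi}
\pi\big((0,\alpha]\cup[1/\alpha,+\infty)\big)<\gamma .
\end{equation}

Consider first the squares with $e_Z\in[\alpha,1/\alpha]$. Let $v_Z$ be $u_n|_Z$, translated to $Y:=(0,1)^2$ and normalised to have zero mean. By Proposition \ref{compact}, the pairs $(e_Z,v_Z)$, for all $n$, form a relatively compact subset of $[\alpha,1/\alpha]\times H^1(Y)$. Along a subsequence, their weighted distributions converge to a measure $\widehat\pi$. This measure is concentrated on pairs $(e,v)$ with $v\in\A(Y)$ and $\Hh(S_{\nabla v})\le Ce$.

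Let $O_l$ be the set of pairs $(e,v)$ such that $v$ has an $s$-family in $Y$, with $s=2^{-l}$ and grid $s\mathbb Z$, for which
$$E_{\vartheta s}\Big(v^{\vartheta s};Y_\gamma\setminus\bigcup\Q\Big)<C_1\gamma e .$$
This set is open. For a suitable constant $C_1$, Lemma \ref{cover} with $\omega=\gamma\alpha$ and \eqref{moll0} show that $\widehat\pi$-a.e.\ pair lies in $O_l$ for all large $l$. Fix $l\ge7$ such that the complement of $O_l$ has $\widehat\pi$-measure less than $\gamma$. For large $n$, the squares under consideration whose pair is not in $O_l$ have total weight less than $\gamma$. In each of the others we use the family provided by $O_l$.

Now $t=\vartheta2^{-l}$ is fixed. Let $\alpha':=\min\{\alpha,\gamma t\}$. By \eqref{pi}, for large $n$ the squares with $e_Z\in[\alpha',\alpha]\cup[1/\alpha,1/\alpha']$ have total weight less than $\gamma$. Finally, if $e_Z<\alpha'$ or $e_Z>1/\alpha'$, then \eqref{point} and Lemma \ref{local} give, for large $n$,
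$$
E_t(u_n^t;Z_\gamma)\le\frac Ct\big(\e_ne_Z+\min\{e_Z^2,1\}\big)\le C\gamma e_Z .
$$
Summing over $Z$ completes the proof.
\end{proof}

\subsection{Rigidity where the energy is small}

Stress-free inclusions rule out an estimate of $u$ on a whole disc in terms of the elastic energy alone. Such an estimate does hold on most of the disc.

\begin{Lemma}\label{calm}
There exists $\delta_0>0$ with the following property. Let $u$ be smooth on the closure of a disc $B$ of radius $\rho\ge\e$, and suppose that $e:=E_\e(u;B)\le\delta_0\rho$. Then there is an affine map $T_B$, with $\nabla T_B\in K$, such that
\begin{gather}
|u-T_B|^2\le C\e e\quad\text{on }\tfrac12B\text{, outside a set of area }10^{-7}|\tfrac12B|,\label{most}\\
\int_B\big(|\nabla u-\nabla T_B|^2+\rho^{-2}|u-T_B|^2\big)\,dx\le C\rho e .\label{rough}
\end{gather}
\end{Lemma}
\begin{proof}
By scaling, let $B=B_1$. In this proof, ``small'' means tending to $0$ with $\delta_0$, and ``most'' means outside a set of small measure.

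By Lemma \ref{local} there is an affine map $T_0$, with gradient $F\in K_i$, such that $\|u-T_0\|^2_{H^1}\le Ce$. Let $h:=\dist(\nabla u,K_i)$. Choose $c>0$ so that, on $\{h\le2c\}$, we have $h=\dist(\nabla u,K)$ and, in case (F), $\det\nabla u\ge c$. As in \eqref{MM}, the coarea formula gives $c'\in(c,2c)$ such that $\Gamma:=\{h=c'\}$ has small length. The length of $u(\Gamma)$ is also small, because $\nabla u$ is bounded on $\Gamma$.

Choose $\rho'\in(3/4,1)$ such that $\partial B_{\rho'}$ misses $\Gamma$, and such that $u-T_0$ and $\nabla u-F$ are small in $L^2(\partial B_{\rho'})$. On this circle $h<c'$ and $|u-T_0|$ is uniformly small. Let $V:=B_{\rho'}\cap\{h<c'\}$ and $\zeta:=(\e e)^{1/2}$, so that $\int_Vh\,dx\le C\zeta$.

Most lines miss a set of small length. Hence most pairs $x,x'\in B_{1/2}$ satisfy $[x,x']\subset V$. The integral of $\int_{[x,x']}h\,d\Hh$ over these pairs is at most $C\zeta$. In case (P) this line integral bounds $|u(x)-u(x')-F(x-x')|$, and \eqref{most} follows by fixing a suitable $x'$.

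Consider now case (F). Let $X$ be the intersection of the ellipse $T_0(B_{5/8})$ with the unbounded component of $\R^2\setminus u(\Gamma)$. It contains most of this ellipse. At points of $X$, the degree of $u$ on $B_{\rho'}$ is $1$. The degree on $B_{\rho'}\cap\{h>c'\}$ is $0$, since the boundary of this set lies in $\Gamma$. As $\det\nabla u>0$ in $V$, every $y\in X$ has exactly one preimage $w(y)\in V$. The map $w$ is smooth, with $\nabla w=(\nabla u)^{-1}\circ w$. Since $\|u-T_0\|_{H^1}$ is small, the area formula shows that $|w(X)|$ is close to $|B_{5/8}|$, while $|w(X)\setminus B_{5/8}|$ is small. Thus $w(X)$ contains most of $B_{1/2}$.

The Jacobian of $w$ is bounded. Hence, for most pairs $x,x'\in B_{1/2}$, both points lie in $w(X)$, $[x,x']\subset V$, and the line through $u(x)$ and $u(x')$ misses $u(\Gamma)$. Then $[u(x),u(x')]\subset X$. Integrating $\nabla u$ and $F\nabla w$ along these two segments, we obtain
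$$
\big||u(x)-u(x')|-|F(x-x')|\big|\le\int_{[x,x']}h\,d\Hh+C\int_{[u(x),u(x')]}h\circ w\,d\Hh .
$$
The integral of the right-hand side over these pairs is at most $C\zeta$. Call a pair \emph{good} if the left-hand side is at most $C'\zeta$. By taking $\delta_0$ small and $C'$ large, we can make the measure of the other pairs as small as we wish.

We can therefore find $x_1,x_2,x_3$, near the vertices of a fixed equilateral triangle, with the following properties. They form good pairs with each other, $|u-T_0|$ is small at each of them, and each forms a good pair with every $x\in B_{1/2}$ outside one set of area $10^{-7}|B_{1/2}|$. The triangles with vertices $u(x_l)$ and $Fx_l$ are non-degenerate and equally oriented, and their side lengths differ by at most $C\zeta$. So there is an affine map $T_B$, with gradient in $K_i$, such that $|u(x_l)-T_B(x_l)|\le C\zeta$.

If $x$ forms good pairs with the three points, then $|u(x)-T_B(x_l)|^2$ and $|T_B(x)-T_B(x_l)|^2$ differ by at most $C\zeta$. Subtracting these relations for different $l$ bounds two independent components of $u(x)-T_B(x)$ by $C\zeta$. This proves \eqref{most}.

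In both cases \eqref{most} implies $|T_B-T_0|^2\le Ce$ on $B$, and \eqref{rough} follows.
\end{proof}

We call a disc \emph{calm} if it satisfies the hypotheses of Lemma \ref{calm}. Suppose that $B$ and $B'\subset\frac12B$ are calm and that the ratio of their radii is at least $10^{-3}$. Then the two estimates \eqref{most} hold simultaneously on at least half of $\frac12B'$. Therefore
\begin{equation}\label{compare}
\sup_B|T_B-T_{B'}|^2+\rho^2|\nabla T_B-\nabla T_{B'}|^2\le C\e E_\e(u;B).
\end{equation}
Decreasing $\delta_0$, we may assume that $\nabla T_B$ and $\nabla T_{B'}$ then lie in the same well.

\begin{Lemma}\label{line}
Let $B$ be a disc of radius $\rho$, centred on the boundary $S$ of a rectangle whose sides have length at least $4\rho$. Let $u$ be smooth on $\overline B$, let $\e\le t\le\rho/100$ and $\delta\le\delta_0/200$, and assume that
$$
E_\e\big(u;B\cap\{\dist(\cdot,S)<\sigma\}\big)\le\delta\sigma\quad\text{for every }\sigma>0 .
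$$
Then there exists $\widetilde u\in H^1(\frac14B;\R^d)$, equal to $u$ where $\dist(\cdot,S)\le2t$, such that
$$
\int_{\frac14B}\big(|\nabla\widetilde u-\nabla T_B|^2+\rho^{-2}|\widetilde u-T_B|^2\big)\,dx\le C(\e\delta\rho+t^2).
$$
\end{Lemma}
\begin{proof}
Choose finitely many discs $B^l=B(x_l,\rho_l)$, with $x_l\in\frac14\overline B$ and $\rho_l=10t+\frac1{10}\dist(x_l,S)$, which have bounded overlap and are such that the discs $\frac1{20}B^l$ cover $\frac14\overline B$. Let $\{\phi_l\}$ be a partition of unity on $\frac14B$, with $\phi_l$ supported in $\frac1{10}B^l$ and $|\nabla\phi_l|\le C/\rho_l$.

We have $B^l\subset\frac12B$ and $E_\e(u;B^l)\le11\delta\rho_l$, so $B^l$ and $\frac1{10}B^l$ are calm. If the supports of $\phi_l$ and $\phi_{l'}$ meet, we compare both $T_{B^l}$ and $T_{B^{l'}}$ with $T_{\frac1{10}B^l}$ by means of \eqref{compare}. In particular, all the gradients $\nabla T_{B^l}$ lie in one well $K_i$.

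Set $\widetilde u:=\sum_l\phi_lv_l$. Here $v_l:=u$ if the support of $\phi_l$ meets $\{\dist(\cdot,S)\le2t\}$, in which case $\rho_l\le11t$, and $v_l:=T_{B^l}$ otherwise. By \eqref{compare} and \eqref{rough},
$$
\int_{\frac14B}\dist^2(\nabla\widetilde u,K_i)\,dx\le C\e\sum_lE_\e(u;B^l)+Ct\sum_{\rho_l\le11t}E_\e(u;B^l)\le C(\e\delta\rho+t^2).
$$
Theorem \ref{FJM} and the Poincar\'e inequality give the claim with some affine map $T$ in place of $T_B$.

Some point of $\frac15B$ is at distance at least $\rho/10$ from $S$, and it lies in a disc $\frac1{20}B^l$ with $\rho_l\ge\rho/200$. On that disc we compare $T$ with $\widetilde u$ and $\widetilde u$ with $T_{B^l}$, and then we apply \eqref{compare} to $B$ and $B^l$. This gives $|T-T_B|^2\le C(\e\delta\rho+t^2)$ on $B$.
\end{proof}

\section{Proof of the main result}\label{proof}

Statement i) is Proposition \ref{compact}. We first show that ii) implies iii), and then we prove ii).

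\subsection{Lower and upper bounds}

\begin{Proposition}\label{bounds}
Let $u\in\A(\Omega)$.
\begin{itemize}
\item[i)] Let $\e_n\to0^+$ and $u_n\to u$ in $L^1$, with bounded energy. If the measures $E_{\e_n}(u_n;\cdot)$ converge weakly* to $\mu$, then $\mu\ge k(\tau_u)\Hh\lfloor S_{\nabla u}$.
\item[ii)] $\Gamma\text{-}\limsup_{\e\to0^+}E_\e(u;\Omega)\le\int_{S_{\nabla u}}\kappa(\tau_u)\,d\Hh$.
\end{itemize}
\end{Proposition}
\begin{proof}
i) By Proposition \ref{compact}, $u_n\to u$ in $H^1$. Fix $\gamma$. For $\Hh$-a.e.\ $x\in S_{\nabla u}$ and small $s$, the square $Q=x+sQ_\nu$ is flat for $u$, and hence for $u_n$ when $n$ is large. By (Q2), $\mu(\overline Q)\ge(k(\tau_u(x))-\gamma)s$. We differentiate with respect to $\Hh\lfloor S_{\nabla u}$ and let $\gamma\to0^+$.

ii) Fix $\gamma$ and $\omega$, and let $\Q$ be the family of Lemma \ref{cover} with $s=\e/\vartheta$. To mollify up to the boundary, cover $\partial\Omega$ by finitely many open sets $O_l$, $l\ge1$, near each of which $\Omega$ is a Lipschitz supergraph. Choose smooth signed kernels $\varrho^l$, with integral $1$ and vanishing first moments, and supported so that $u*\varrho^l_\e$ is defined on $\Omega\cap O_l$ for small $\e$. Let $\varrho^0:=\varrho$. Take a corresponding smooth partition of unity $\{\phi_l\}_{l\ge0}$ on $\overline\Omega$, with $\phi_0\in C_c^\infty(\Omega)$ equal to $1$ near the compact set of Lemma \ref{cover}. Define
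$$
u_\e:=\sum_l\phi_l\,(u*\varrho_\e^l)+\sum_{Q\in\Q}\varphi_Q .
$$
Then $u_\e\to u$ uniformly. All the kernels preserve affine maps, and $\nabla u$ is bounded. So, for small $\e$ and $x\in\Omega\setminus\bigcup\Q$, the Poincar\'e inequality in $BV$ gives, as in \eqref{moll0},
$$
f(\nabla u_\e(x),\e\nabla^2u_\e(x))\le\frac{C_\Omega}\e\,\Hh\big(S_{\nabla u}\cap B(x,C_\Omega\e)\big).
$$
The radius can be taken to be $\e$ where $\phi_0$ is locally equal to $1$. The constant $C_\Omega$ does not depend on the partition of unity, since each derivative of $\phi_l$ comes with a factor $\e$. By (Q1) and Lemma \ref{cover},
$$
E_\e(u_\e;\Omega)\le\int_{S_{\nabla u}}\kappa(\tau_u)\,d\Hh+C_\Omega\big(\omega+\gamma\Hh(S_{\nabla u})\big).
$$
Since $\omega$ and $\gamma$ are arbitrary, the proof is complete.
\end{proof}

\subsection{Cutting an optimal sequence}\label{scut}

From now on we suppose, by contradiction, that $\lambda:=\min_\tau k(\tau)/\kappa(\tau)<1$. Among the types that attain this minimum, let $\tau_0$ be one with the smallest $k$. Write $k_0:=k(\tau_0)$ and $\kappa_0:=\kappa(\tau_0)$, so that $k_0=\lambda\kappa_0$. As there are finitely many types, there exists $\Lambda\ge0$, depending only on $f$, such that
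\begin{equation}\label{extremal}
k(\tau)+\Lambda\big(k(\tau)-\lambda\kappa(\tau)\big)\ge k_0\quad\text{for every }\tau .
\end{equation}

Rotating the coordinates, we may assume that $\tau_0$ has normal $e_2$. We write $u_{\tau_0}(x)=F^-x+P(x_2)_+$, $F^+:=F^-+P\otimes e_2$ and $\Psi:=\Psi_{\tau_0}$. Choose $\e_n\to0^+$ and maps $u_n$, smooth on $\overline{Q_{e_2}}$, such that $u_n\to u_{\tau_0}$ in $H^1$ and $E_{\e_n}(u_n;Q_{e_2})\to k_0$. We drop the index $n$ and set
$$
\mu(U):=E_\e(u;U\cap Q_{e_2}),\qquad\mu[J]:=\mu(J\times\R).
$$
By Proposition \ref{bounds} i) and the convergence of the total mass, $\mu$ converges to $k_0\Hh$ on the interface. Hence, as $n\to+\infty$,
\begin{equation}\label{conc}
\sup_J\big|\mu[J]-k_0|J|\big|\to0,\qquad\mu(\{|x_2|>h\})\to0\quad\text{for every }h>0,
\end{equation}
where $J$ ranges over the subintervals of $(-\frac12,\frac12)$.

By \eqref{MM} and \eqref{conc}, for large $n$ there is a horizontal section of $Q_{e_2}$ on which $\Psi(\nabla u)\ge\frac12$, and another on which $\Psi(\nabla u)\le-\frac12$. Integrating vertically and using \eqref{MM}, we obtain $c_1>0$, depending only on $f$, such that
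\begin{equation}\label{lower}
\mu[J]\ge c_1|J|\quad\text{for all such }J .
\end{equation}

Let $H\ge1$ and $0<\delta<c_1/2$ be parameters, to be fixed later, and let $\ell_*:=1/(1000H)$.

\begin{Definition}\label{cut}
A point $a\in(-\frac14,\frac14)$ is an \emph{$r$-cut}, at height $z$, if for every $\sigma>0$
\begin{equation}\label{cuteq}
\mu[(a-\sigma,a+\sigma)]\le H\sigma,\qquad
\mu\big(\{|x_1-a|<\sigma,\ |x_2-z|>H(\sigma+r)\}\big)\le\delta\sigma .
\end{equation}
\end{Definition}

Thus $r$ measures the thickness of the layer at $a$. An $r$-cut is also an $r'$-cut for $r'>r$. The next result ends the layer at two cuts, using a parameter $t$ which may be much larger than $\e$.

\begin{Proposition}\label{glue}
There exists $\delta(H)>0$ such that the following holds for $\delta\le\delta(H)$. Let $\beta\in(0,\frac14)$, $L\ge L(H,\beta)$, and let $n$ be large, depending on these parameters. Let $a<b$ be $r$-cuts with $\ell:=b-a=Lr\le\ell_*$ and $r\ge1000\e$. Then there is a rectangle $D=(a,b)\times(h^-,h^+)$, compactly contained in $Q_{e_2}$, such that, for every $t\in[\e,r/1000]$:
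\begin{itemize}
\item[i)] $\mu(\{\dist(\cdot,\partial D)<\sigma\})\le CH\sigma$ for $0<\sigma\le\ell$;
\item[ii)] $\Psi(\nabla u^t)=\pm1$ on $(a,b)\times\{h^\pm\}$;
\item[iii)] every $v\in H^2(D;\R^d)$ which equals $u^t$ near $\partial D$ satisfies
$$
\kappa_0\ell\le E_t(v;D)+C\beta\ell+C_{H,\beta}\,\frac{\e\delta\ell+r^2\log L}t .
$$
\end{itemize}
\end{Proposition}
\begin{proof}
Let $z,z'$ be the heights of the two cuts, and set $p:=(a,z)$ and $q:=(b,z')$.

\emph{Step 1: affine maps above and below a cut.} Taking $\sigma=\ell_*$ in \eqref{cuteq}, and using \eqref{conc} and \eqref{lower}, we get $|z|,|z'|\le1/100$. Let
$$u_p(x):=c_p+F^-x+P(x_2-z)_+ ,$$
where $c_p$ is such that $u-u_p$ has zero mean on $B(p,8Hr)$. Denote by $u_p^\pm$ the two affine pieces of $u_p$. Since $|\nabla u|^2\le C(1+f)$, the first condition in \eqref{cuteq} gives
\begin{equation}\label{core}
\int_{B(p,8Hr)}\big(|\nabla(u-u_p)|^2+r^{-2}|u-u_p|^2\big)\,dx\le C_Hr^2 .
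\end{equation}

For $2Hr\le\sigma\le\frac18$, the disc $B(p\pm\sigma e_2,\sigma/(4H))$ is calm by \eqref{cuteq}. So are the smaller concentric discs of radius at least $\e$. Let $T^\pm_\sigma$ be the corresponding affine map. A chain of at most $C_H$ applications of \eqref{compare} shows that
$$|T^\pm_\sigma-T^\pm_{\sigma'}|\le C_H(\e\delta\sigma)^{1/2}\quad\text{on }B(p,2\sigma),\quad\text{if }\sigma\le\sigma'\le2\sigma .$$
By \eqref{rough}, \eqref{conc} and the convergence of $u$, we have $|\nabla T^\pm_{1/8}-F^\pm|\le1/L$ for large $n$, uniformly in $p$. By \eqref{rough} and \eqref{core}, $|T^\pm_{2Hr}(p)-u_p(p)|\le C_Hr$. We sum the differences of the gradients from $\sigma$ up to $\frac18$, and those of the values at $p$ from $2Hr$ up to $\sigma$. Both sums are geometric. For $2Hr\le\sigma\le20H\ell$ we have $\sigma/L\le20Hr$, and we obtain
\begin{equation}\label{chain}
|T^\pm_\sigma-u_p^\pm|\le C_H\big(r+(\e\delta\sigma)^{1/2}\big)\quad\text{on }B(p,2\sigma).
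\end{equation}
If $\delta$ is small and $L$ is large, $\nabla T_\sigma^\pm$ lies in the well of $F^\pm$. The same statements hold at $q$.

\emph{Step 2: the rectangle.} Since $\mu[(a,b)]>2\delta\ell$, the two bands given by \eqref{cuteq} with $\sigma=\ell$ intersect. Hence $|z-z'|\le4H\ell$. By \eqref{cuteq} with $\sigma=2\ell$ and the one-dimensional maximal inequality, there are $h^\pm$, with $\pm(h^\pm-z)\in(8H\ell,9H\ell)$, such that
$$
\mu\big((a-\ell,b+\ell)\times(h^\pm-\sigma,h^\pm+\sigma)\big)\le C\delta\sigma\quad\text{for }0<\sigma\le\ell .
$$
This defines $D$ and proves i).

For $x\in\partial D$ with $\sigma(x):=\dist(x,\{p,q\})\ge2Hr$, let $B^x$ be the disc with centre $x$ and radius $\min\{\sigma(x),\ell\}/(4H)$. It satisfies the hypotheses of Lemma \ref{line} for $S=\partial D$, with $C\delta$ in place of $\delta$. We continue the chains of Step 1 along $\partial D$. They show that $T_{B^x}$ satisfies \eqref{chain} with $\sigma=\sigma(x)$, relative to the nearer of $p$ and $q$. On the horizontal sides it satisfies \eqref{chain} relative to both.

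Set $\Delta:=r+(\e\delta\ell)^{1/2}$. The constants $u_p^--u_q^-=c_p-c_q$ and $u_p^+-u_q^+=c_p-c_q+P(z'-z)$ are thus bounded by $C_H\Delta$. Therefore
\begin{equation}\label{mismatch}
|c_p-c_q|+|z-z'|\le C_H\Delta\le C_H\ell/\sqrt L .
\end{equation}

For $x$ on a horizontal side, we further continue the chain through concentric discs down to $B(x,t)$. The well does not change. By \eqref{rough}, $|\nabla u^t(x)-\nabla T_{B(x,t)}|^2\le C\delta$, and ii) follows.

\emph{Step 3: extension across $\partial D$.} Let $\xi\in C_c^\infty(B(q,\beta\ell);[0,1])$ equal $1$ on $B(q,\beta\ell/2)$, with $|\nabla\xi|\le C/(\beta\ell)$. Define
$$
u_0(x):=c_p+(c_q-c_p)\xi(x)+F^-x+P\big(x_2-z-(z'-z)\xi(x)\big)_+ .
$$
Then $u_0=u_q$ on $B(q,\beta\ell/2)$ and $u_0=u_p$ outside $B(q,\beta\ell)$. If $L$ is large, \eqref{mismatch} ensures that the interface of $u_0$ is a $1$-Lipschitz graph which meets none of the discs $B^x$. Also, $B(q,8Hr)\subset B(q,\beta\ell/2)$.

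Cover $\partial D\setminus(B(p,4Hr)\cup B(q,4Hr))$ by discs $\frac1{16}B^{x_l}$, with at most $C_H$ centres in each dyadic range of $\sigma_l:=\sigma(x_l)$. Let $\widetilde u_l$ be given by Lemma \ref{line}. Since $t\le r$, that lemma and \eqref{chain} yield
$$
\int_{\frac14B^{x_l}}\big(|\nabla(\widetilde u_l-u_0)|^2+\sigma_l^{-2}|\widetilde u_l-u_0|^2\big)\,dx\le C_{H,\beta}\,(r^2+\e\delta\sigma_l).
$$
Here we have used that $u_0$ equals $u_p$ or $u_q$ on $B^{x_l}$ if $\sigma_l<\beta\ell/4$, and \eqref{mismatch} otherwise.

We combine the functions $\widetilde u_l-u_0$ on $\frac14B^{x_l}$, and $u-u_0$ on $B(p,8Hr)$ and $B(q,8Hr)$, by means of cut-off functions adapted to these discs. We choose the cut-off functions so that their sum is $1$ within distance $2t$ of $\partial D$. We then multiply by a cut-off function of $x_1$, equal to $1$ on $(a-\beta\ell/2,b+\beta\ell/2)$ and supported in $(a-\beta\ell,b+\beta\ell)$. There are at most $C_H\log L$ dyadic ranges, and $\sum_l\sigma_l\le C_H\ell$. Recalling \eqref{core}, we obtain a compactly supported $g\in H^1(\R^2;\R^d)$ such that $w:=u_0+g$ equals $u$ within distance $2t$ of $\partial D$, and
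\begin{equation}\label{g}
\int_{\R^2}|\nabla g|^2\,dx\le C_{H,\beta}\,(\e\delta\ell+r^2\log L).
\end{equation}

\emph{Step 4: the competitor.} Let $S:=(a-2\beta\ell,b+2\beta\ell)\times\R$. The map equal to $v$ in $D$ and to $w^t$ outside $D$ belongs to $H^2_{\rm loc}$. It equals $u_p^t$ outside a compact subset of $S$. By Lemma \ref{cell} ii) and \eqref{growth},
$$
\kappa_0\ell\le E_t(v;D)+E_t(w^t;S\setminus D)\le E_t(v;D)+CE_t(u_0^t;S\setminus D)+\frac Ct\int_{\R^2}|\nabla g|^2\,dx .
$$
The points of $S\setminus D$ within distance $t$ of the interface of $u_0$ contribute at most $C\beta\ell$ to $E_t(u_0^t;S\setminus D)$. By \eqref{point} and \eqref{mismatch}, the other points contribute at most $C_H\Delta^2/t$. Together with \eqref{g}, this proves iii).
\end{proof}

\subsection{Equality of the two cell formulas}

Let $\mathsf g:=\kappa_0-k_0>0$. We fix the parameters in the following order.
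\begin{enumerate}
\item $H$ is large, depending only on $f$. The lower bounds it must satisfy appear below, and they involve only constants that do not depend on $H$.
\item $\beta_0$, and then $\delta\le\delta(H)$, are so small that $C\beta_0+C_{H,\beta_0}\delta\le\mathsf g/4$, with the constants of Proposition \ref{glue}.
\item $\gamma_1\le\mathsf g/4$ is a sufficiently small multiple of $\delta$, and $\gamma$ is a sufficiently small multiple of $\gamma_1$. The number $\gamma$ determines $\vartheta,\eta$ and $M$ as in Subsection \ref{sflat}.
\item $N\ge\max\{M^2,10^5\}$ and $L_0\ge\max\{L(H,\gamma),L(H,\beta_0)\}$ are such that
\begin{equation}\label{choice}
\frac HL+C_{H,\gamma}M\Big(\frac\delta N+\frac{\log L}L\Big)\le\gamma\quad\text{for every }L\ge L_0 .
\end{equation}
\item $L_1\ge13L_0/\gamma$ is large in terms of all the previous parameters, as required in \eqref{final}.
\item Finally, $n$ is large.
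\end{enumerate}

\begin{Lemma}\label{descent}
Let $J=(a,b)$ have length $\ell=Lr\le\ell_*$, where $L\in\{L_0,L_1\}$, $r\ge N\e$, and $a,b$ are $r$-cuts. Then
\begin{equation}\label{almost}
\mu[J]\ge(k_0-C\gamma)\ell .
\end{equation}
Suppose, in addition, that $\mu[J]\le(k_0+\gamma_1)\ell$. Then there exist $z_J\in\R$ and a constant $C_2\ge1$, depending only on $f$, such that:
\begin{itemize}
\item[i)] $\mu(J\times\{|x_2-z_J|>C_2\ell\})\le C_2\gamma_1\ell$;
\item[ii)] every $a'$ in the middle half of $J$, outside a set of measure $\ell/1000$, satisfies \eqref{cuteq} for all $\sigma\le\ell/4$, with $r/100$ in place of $r$, at a height $z$ with $|z-z_J|\le C_2\ell$.
\end{itemize}
\end{Lemma}
\begin{proof}
We may assume throughout that $\mu[J]\le(k_0+\gamma_1)\ell$, since otherwise \eqref{almost} is obvious.

\emph{Step 1: coarse graining.} Let $D$ be given by Proposition \ref{glue} with $\beta=\gamma$. Apply Proposition \ref{coarse} in $D$ to obtain $s$, $\Q$ and $t=\vartheta s\in[r/M,r/1000]$. By \eqref{moll} and Proposition \ref{glue} i), $E_t(u^t;D\setminus D_{2r})\le CHr\le C\gamma\ell$. Thus
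\begin{equation}\label{rest}
E_t\Big(u^t;D\setminus\bigcup\Q\Big)\le C\gamma\ell .
\end{equation}
By (Q2), $\sum_Qs\le C\ell$ and
\begin{equation}\label{ksum}
\sum_{Q\in\Q}k(\tau_Q)s\le\mu[J]+C\gamma\ell .
\end{equation}
Now use $v:=u^t+\sum_Q\varphi_Q$ in Proposition \ref{glue} iii). By (Q1), \eqref{rest} and \eqref{choice},
\begin{equation}\label{kappasum}
\sum_{Q\in\Q}\kappa(\tau_Q)s\ge(\kappa_0-C\gamma)\ell .
\end{equation}
Since $k\ge\lambda\kappa$, these two inequalities imply \eqref{almost}.

\emph{Step 2: a single interface.} We sum \eqref{extremal} over $\Q$. By \eqref{ksum} and \eqref{kappasum},
$$
k_0\sum_{Q}s\le(1+\Lambda)(k_0+C\gamma_1)\ell-\Lambda(k_0-C\gamma)\ell ,
$$
so that $\sum_Qs\le(1+C\gamma_1)\ell$.

Let $\psi:=\Psi(\nabla u^t)$. By Proposition \ref{glue} ii), $\partial_2\psi$ has integral $2$ on every vertical section of $D$. By \eqref{MM} and \eqref{rest}, the integral of $|\nabla\psi|$ over $D\setminus\bigcup\Q$ is at most $C\gamma\ell$. By (Q3), $\int_Q\partial_2\psi\,dx\le(2+2\gamma)s$ for squares of type $\tau_0$. For all other squares this integral is at most $(2-c+2\gamma)s$, because there are finitely many types. Hence the sides of the squares of other types add up to at most $C\gamma_1\ell$.

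The vertical sections that meet no square have measure at most $C\gamma\ell$. So the grid intervals $I$ which lie under a square of type $\tau_0$ have total length at least $(1-C\gamma_1)\ell$. Choose one such square $Q_I$ over each of them. By (Q2), these squares carry energy at least $(k_0-C\gamma_1)\ell$. The rest of $J\times\R$ therefore carries at most $C\gamma_1\ell$.

Let $c_2>0$ be a small constant. We discard the intervals with $\mu((I\times\R)\setminus Q_I)>c_2s$, and we call the others, and their squares, \emph{retained}. The retained intervals still have total length at least $(1-C\gamma_1)\ell$. Let $\mu'$ be the restriction of $\mu$ to the part of $J\times\R$ outside the retained squares. By (Q2) again,
\begin{equation}\label{excess}
\mu'(\R^2)\le C\gamma_1\ell .
\end{equation}

\emph{Step 3: heights.} Let $z_I$ be the height of the centre of a retained square. By (Q4), the mean of $\Psi(\nabla u)$ over $I\times\{y\}$ is at least $\frac34$ for some $y\in(z_I+s/2,z_I+s)$. By \eqref{MM}, if $c_2$ is small, this mean is at least $\frac12$ for every $y\in(z_I+s,\frac12)$. Likewise, it is at most $-\frac12$ for every $y\in(-\frac12,z_I-s)$.

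Let $I,I'$ be retained, and let $\widehat I$ be the smallest interval containing both. If $z_I+s<y<z_{I'}-s$, the variation of $\Psi(\nabla u)$ on $\widehat I\times\{y\}$ is at least $1$. By \eqref{MM},
\begin{equation}\label{heights}
|z_I-z_{I'}|\le2s+C\mu[\widehat I].
\end{equation}
In particular, all these heights lie within $C\ell$ of one of them, which we call $z_J$. Then i) follows from \eqref{excess}.

By \eqref{excess} and the maximal inequality, the following holds for every $a'\in J$ outside a set of measure $C(\gamma_1/\delta+1/C_3)\ell$. The point $a'$ lies in a retained interval $I$ and, for all $\sigma>0$,
$$
\mu[J\cap(a'-\sigma,a'+\sigma)]\le C_3\sigma,\qquad\mu'(\{|x_1-a'|<\sigma\})\le\delta\sigma .
$$
We choose $C_3$ large and $\gamma_1/\delta$ small, so that the exceptional set has measure at most $\ell/1000$. By \eqref{heights}, every retained square that meets $\{|x_1-a'|<\sigma\}$ lies in $\{|x_2-z_I|\le CC_3(\sigma+s)\}$. Since $s\le r/100$, statement ii) holds with $z=z_I$, provided $H\ge CC_3$.
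\end{proof}

\begin{Proposition}\label{stop}
Every $x\in[-\frac18,\frac18]$ lies in an open interval $J$, with $L_1N\e/13\le|J|\le\ell_*$, whose endpoints are $(|J|/L_1)$-cuts and for which
\begin{equation}\label{heavy}
\mu[J]>(k_0+\gamma_1)|J| .
\end{equation}
\end{Proposition}
\begin{proof}
We construct nested intervals $J_l=(a_l,b_l)\ni x$, of length $\ell_l$, whose endpoints are $r_l$-cuts with $r_l:=\ell_l/L_1$.

By \eqref{conc}, $\mu(\{|x_2|>\ell_*/(2L_1)\})\to0$. If $H$ is large, the maximal inequality therefore provides $r_0$-cuts $a_0,b_0$, at height $0$, with $x-a_0,\,b_0-x\in[0.4\ell_*,0.5\ell_*]$. For the first condition in \eqref{cuteq}, we apply the maximal inequality to $\mu$ restricted to $\{|x_1-x|<2\ell_*\}$, and we use \eqref{conc} when $\sigma\ge\ell_*$. For large $n$ all this is uniform in $x$, and $r_0\ge N\e$.

Suppose that $J_0,\dots,J_l$ have been constructed. We stop if $J_l$ satisfies \eqref{heavy} or if $r_l<N\e$. Otherwise, we use Lemma \ref{descent} ii) to choose $a_{l+1},b_{l+1}$ with
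$$
x-a_{l+1},\ b_{l+1}-x\in[0.04\,\ell_l,\,0.05\,\ell_l].
$$
Then $\ell_l/13\le\ell_{l+1}\le\ell_l/10$. Each new endpoint $a'$ satisfies \eqref{cuteq} with $r_{l+1}$, at some height $z$, for $\sigma\le\ell_l/4$. We must check the larger values of $\sigma$.

For $j<l$, \eqref{lower} gives $\mu[J_{j+1}]>C_2\gamma_1(\ell_j+\ell_{j+1})$. Hence the bands of Lemma \ref{descent} i) for $J_j$ and $J_{j+1}$ intersect, and $|z_{J_j}-z_{J_{j+1}}|\le2C_2\ell_j$. Summing, we get $|z-z_{J_j}|\le4C_2\ell_j$ for all $j\le l$.

If $\ell_{j+1}/4<\sigma\le\ell_j/4$, then $(a'-\sigma,a'+\sigma)\subset J_j$ and $\ell_j\le52\sigma$. So \eqref{cuteq} follows from Lemma \ref{descent} i) and from $\mu[J_j]\le2k_0\ell_j$, provided $H\ge\max\{260C_2,104k_0\}$ and $52C_2\gamma_1\le\delta$.

Finally, by \eqref{conc} the band for $J_0$ meets $\{|x_2|\le\ell_0\}$, so that $|z|\le6C_2\ell_0$. For $\sigma>\ell_0/4$, \eqref{cuteq} then follows from \eqref{conc}. Thus the new endpoints are $r_{l+1}$-cuts, with the same $H$ and $\delta$.

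The construction stops after finitely many steps, at an interval $J$ of length $\ell=L_1r$ with $r\ge N\e/13$. Suppose that \eqref{heavy} fails, so that $r<N\e$. Apply Proposition \ref{glue} with $t=\e$ and $\beta=\beta_0$ to $v:=\phi u+(1-\phi)u^\e$. Here $\phi$ is a cut-off function at scale $\e$, equal to $1$ on $D_{2\e}$ and to $0$ outside $D_\e$.

Since mollification preserves affine maps, the $L^2$ norms of $\e^{-1}(u-u^\e)$ and $\nabla(u-u^\e)$ on $D\setminus D_{2\e}$ are bounded by $C\e$ times the $L^2$ norm of $\nabla^2u$ on $\{\dist(\cdot,\partial D)<3\e\}$. By \eqref{growth} and Proposition \ref{glue} i), we get $E_\e(v;D)\le\mu[J]+CH\e$. Dividing the inequality in Proposition \ref{glue} iii) by $\ell$, we find
\begin{equation}\label{final}
\kappa_0\le k_0+\gamma_1+C\beta_0+C_{H,\beta_0}\delta+\frac{CH+C_{H,\beta_0}N\log L_1}{L_1}\le k_0+\frac34\mathsf g ,
\end{equation}
by the choice of $L_1$. This is impossible, so $J$ satisfies \eqref{heavy}.
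\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
From the intervals of Proposition \ref{stop}, select a minimal finite cover of $[-\frac18,\frac18]$, and number its intervals from left to right. Those with even index are pairwise disjoint, and so are those with odd index. One of these two families has total length at least $\frac18$. Let $\widehat J$ be the smallest interval containing this family.

Let $G$ be the gap between two consecutive members $J,J'$ of the family. It is contained in an interval of the cover, so $|G|\le\ell_*$. Set $\ell':=\max\{|J|,|J'|\}$. The endpoints of $G$ are $(\ell'/L_1)$-cuts.

If $|G|\ge\gamma\ell'$, then $r:=|G|/L_0\ge13\ell'/L_1\ge N\e$, and \eqref{almost} gives $\mu[G]\ge(k_0-C\gamma)|G|$. The remaining gaps have total length at most $2\gamma$. Adding these estimates to \eqref{heavy}, we obtain
$$
\mu[\widehat J]\ge k_0|\widehat J|+\frac{\gamma_1}8-C\gamma\ge k_0|\widehat J|+\frac{\gamma_1}{16}.
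$$
For large $n$ this contradicts \eqref{conc}. Hence $\lambda=1$, and statement ii) follows from Lemma \ref{cell} i). Statement iii) is then a consequence of Propositions \ref{compact} and \ref{bounds}.
\end{proof}

\end{document}
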